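# Faster weakly and strongly polynomial algorithms for the linear Arrow–Debreu market

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear Arrow–Debreu market with $n$ agents and $m$ positive integer utilities bounded by $U$. We compute an exact equilibrium in $\tilde O(n^2\sqrt m\log(nU))$ expected arithmetic operations. The best previous bound was $O(mn^2\log(nU))$. We also give a randomized strongly polynomial algorithm with $O(n^5\log^2 n)$ expected operations. The best previous strongly polynomial bound was $O(n^{10}\log^2 n)$.

## 1. Results

There are $n\ge2$ agents. Agent $i$ owns one unit of good $i$ and has integer utility $0\le u_{ij}\le U$ for good $j$. Let $V$ consist of the buyers $b_i$ and the goods $g_j$. Let $E=\{(b_i,g_j):u_{ij}>0\}$ and $m=|E|$.

An *equilibrium* consists of prices $p>0$ and a money flow $f\ge0$ on $E$ with $\sum_jf_{ij}=p_i$ and $\sum_if_{ij}=p_j$. The flow may use only *best edges*, those with $u_{ij}/p_j=\max_k u_{ik}/p_k$. We assume that the digraph $\{(i,j):u_{ij}>0\}$ is strongly connected. Computing an equilibrium in general reduces to this case [DM, §2.5].

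Jain [J] gave the first polynomial algorithm. Later bounds on the number of arithmetic operations are as follows.

| Source | Operations | Type |
|---|---|---|
| Ye [Y] | $O(n^6\log(nU))$ | interior point |
| Duan, Mehlhorn [DM] | $O(n^9\log(nU))$ | combinatorial |
| Duan, Garg, Mehlhorn [DGM] | $O(n^6\log^2(nU))$ | combinatorial |
| Jiang, Lee, Song, Wong [JLSW] | $O(mn^2\log(nU))$ | randomized cutting plane |
| Garg, Végh [GV] | $O(n^{10}\log^2n)$ | strongly polynomial |

We improve the last two bounds by polynomial factors. The notation $\tilde O$ hides powers of $\log n$. "With high probability" (w.h.p.) means probability at least $1-n^{-c}$ for any fixed $c$. Call $p>0$, $f\ge0$ an *$\varepsilon$-equilibrium* if
$$\sum_i\Big|p_i-\sum_jf_{ij}\Big|+\sum_j\Big|p_j-\sum_if_{ij}\Big|+\sum_{i,j}f_{ij}\Big(1-\frac{u_{ij}/p_j}{\max_ku_{ik}/p_k}\Big)\le\varepsilon\sum_jp_j. \tag{1}$$

**Theorem 1.**
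(a) For $2^{-\mathrm{poly}(n)}\le\varepsilon\le1/2$, an $\varepsilon$-equilibrium can be computed w.h.p. in $\tilde O(n\sqrt m\log(1/\varepsilon))$ arithmetic operations.
(b) An exact equilibrium can be computed in $\tilde O(n^2\sqrt m\log(nU))$ expected arithmetic operations.

For dense markets, (a) is nearly linear in the number of utilities, and (b) lowers the exponent of $n$ from 4 to 3.

**Theorem 2.** An exact equilibrium can be computed in $O(n^5\log^2n)$ expected arithmetic operations, all on rationals of size polynomial in the input size.

The algorithm of Theorem 2 raises prices by pivoting on forests, and its bound also improves on [DM, DGM]. Both exact algorithms are randomized, and their output is always correct. Theorem 1 is stated for exact arithmetic, as is the Laplacian solver it uses.

**Credit.** Sampling the updates of an interior point method comes from [CLS]. Sampling them through expanders comes from the matching algorithm of [BLN+]. We supply a central path for exchange markets whose Newton systems are nearly Eulerian Laplacians, and an implementation whose cost per step does not depend on the range of the prices.

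Theorem 2 keeps the outer loop of [GV] and replaces its Duan–Mehlhorn subroutine. Pivoting for these markets goes back to Eaves [E]. Counting pivots under an exponentially distributed perturbation is inspired by [DH].

### Tools

For an arc $a=(v,w)$ write $\nabla_ax=x_v-x_w$. A digraph with weights $\omega_a>0$ is *Eulerian* if in-weight equals out-weight at each vertex. Its Laplacian $\mathcal L$ and the associated seminorm are given by
$$\langle\mathcal L\delta,x\rangle=\sum_a\omega_a\,\delta_{\mathrm{tail}(a)}\nabla_ax,\qquad \|x\|_{\mathcal L}^2=\langle\mathcal Lx,x\rangle=\tfrac12\sum_a\omega_a(\nabla_ax)^2 .$$

**(T1)** [CKK+, Theorem 1.1 and Corollary 1.2] Take a connected Eulerian digraph with $\mu\le\mathrm{poly}(n)$ arcs and integer weights at most $\mathrm{poly}(n)$, and a vector $b\perp\mathbf 1$. In $\tilde O(\mu)$ operations one can w.h.p. find $\delta$ with $\|\delta-\mathcal L^+b\|_{\mathcal L}\le n^{-c}\|\mathcal L^+b\|_{\mathcal L}$.

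**(T2)** [BBG+, Theorem 4.3] Take a simple $N$-vertex graph undergoing adaptively chosen edge insertions and deletions. One can w.h.p. maintain an explicit partition of its edges into subgraphs of conductance $1/\mathrm{polylog}\,N$ with $\tilde O(N)$ vertices in total. The amortized time per update is $\mathrm{polylog}\,N$.

We also use Freedman's inequality and the vector and matrix Bernstein inequalities. The results needed from [GV] are stated in §5.

## 2. A randomized central path

We give every vertex a fixed subsidy and let money leak from it in proportion to its price. We then close the leaks slowly. Prices grow until the subsidies are negligible.

Let $\theta\le1/10$ be a sufficiently small absolute constant. Let $W\ge\theta^{-2}$ be a parameter of size $\mathrm{polylog}\,n$, fixed in §3.4. The constants in $O(\cdot)$ in Lemmas 4 and 5 do not depend on $\theta$ or $W$.

### 2.1 States

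Add a ground vertex $0$, and extend each vector $x\in\mathbb R^V$ by $x_0=0$ unless stated otherwise. Let $d_v\geq1$ be the degree of $v$ in $E$.

Each $v\in V$ has a value $y_v>0$. We write $y_{g_j}=p_j$ and $y_{b_i}=\beta_i$, where $\beta_i$ is the price of one unit of utility for buyer $i$. The *slack* of $e=(v,w)\in E$ is
$$s_e=1-u_ey_v/y_w<1.$$

A *state* is a triple $(\eta,y,f)$ in which $\eta$ and all $y_v$, $f_e$ and $s_e$ are positive. It determines flows $f_a$ on a set $A$ of auxiliary arcs:

- the *ownership* arc $(g_i,b_i)$ carries $p_i$;
- the *subsidy* arc $(0,v)$ carries $Wd_v$;
- the *leak* arc $(v,0)$ carries $\eta c_vy_v$.

The *residual* $r\in\mathbb R^V$ is the vector of net outflows, so $\langle r,x\rangle=\sum_{a\in A\cup E}f_a\nabla_ax$.

The initial state has $\eta=1$, $p_j=1$, $\beta_i=1/(2\max_ju_{ij})$ and $f_e=1/s_e\le2$. We fix the constants $c_v$ so that $r=0$ in this state. Every initial leak is then at least 1.

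A state defines a norm, with dual norm $\|\cdot\|_*$, and an operator $J$:
$$\|x\|^2=\sum_{a\in A}f_a(\nabla_ax)^2+\sum_{e\in E}f_e^2(\nabla_ex)^2,$$
$$\langle J\delta,x\rangle=\sum_{a\in A}f_a\,\delta_{\mathrm{tail}(a)}\nabla_ax+\sum_{e\in E}f_e^2\,\nabla_e\delta\,\nabla_ex .$$
The subsidy arcs give
$$\|x\|_\infty^2\le\sum_vd_vx_v^2\le\|x\|^2/W. \tag{2}$$

A state is *good* if $\|r\|_*\le\theta$ and $|f_es_e-1|\le\theta$ for all $e$. In a good state every $f_e\ge1/2$.

**Lemma 3.** In a good state the total leak $\Lambda$ lies in $[Wm,3Wm]$, and $\frac13\|\delta\|^2\le\langle J\delta,\delta\rangle\le2\|\delta\|^2$ for all $\delta$.

*Proof.* Testing $r$ against the indicator of $V$ gives $|\Lambda-2Wm|\le\theta\sqrt{\Lambda+2Wm}$. This proves the first claim.

Let $\delta^2$ be the entrywise square. Since $2\delta_{\mathrm{tail}(a)}\nabla_a\delta=(\nabla_a\delta)^2+\nabla_a(\delta^2)$,
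$$\langle J\delta,\delta\rangle=\tfrac12\sum_Af_a(\nabla_a\delta)^2+\sum_Ef_e^2(\nabla_e\delta)^2+\tfrac12\langle r,\delta^2\rangle-\tfrac12\sum_Ef_e\nabla_e(\delta^2).$$
The first two terms sum to between $\frac12\|\delta\|^2$ and $\|\delta\|^2$. By (2), $|\langle r,\delta^2\rangle|\le2\theta\|\delta\|_\infty\|\delta\|\le2\theta\|\delta\|^2/\sqrt W$. By Cauchy–Schwarz and (2), $|\sum_Ef_e\nabla_e\delta\,(\delta_v+\delta_w)|\le\sqrt{2/W}\,\|\delta\|^2$. Now use $W\geq100$. ∎

### 2.2 Steps

A *Newton direction* is a vector $\delta$ with $\|J\delta+r\|_*\le\|r\|_*/10$. By Lemma 3, one exists in every good state, and it satisfies $\|\delta\|\le4\|r\|_*$. Put $z_e=f_e\nabla_e\delta$, so that $\sum_ez_e^2\le\|\delta\|^2$.

For $0\le\alpha\le\theta$, the *full step* moves to $(\eta^+,y^+,\bar f)$, where
$$\eta^+=(1-\alpha)\eta,\qquad y_v^+=(1+\delta_v)y_v,\qquad \bar f_e=\frac{(1-\alpha)f_es_e+\alpha}{s_e^+}.$$

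**Lemma 4.** A full step from a good state has $s_e^+/s_e=1+O(|z_e|)$ and $\bar f_e/f_e=1+O(|z_e|+\alpha)$. Its residual, measured in the old norm, satisfies
$$\|\bar r\|_*\le\|r\|_*/5+O(\alpha\sqrt{Wm}).$$

*Proof.* For $e=(v,w)$, direct calculation gives $s_e^+/s_e=1-q_e$ with
$$q_e=\frac{z_e/(f_es_e)-\nabla_e\delta}{1+\delta_w}=z_e+O(\theta|z_e|+|\nabla_e\delta|).$$
We have $|\nabla_e\delta|\le2|z_e|=O(\theta)$. Therefore
$$\bar f_e/f_e=1+z_e+O(\theta|z_e|+|\nabla_e\delta|+\alpha).$$
By (2), the vector of these error terms has Euclidean norm $O(\theta\|\delta\|+\alpha\sqrt m)$. This also bounds the dual norm of their contribution to $\bar r$.

Each auxiliary flow is multiplied by $1+\delta_{\mathrm{tail}(a)}$, exactly as $J$ predicts. The leaks have an extra factor $1-\alpha$, which contributes dual norm $O(\alpha\sqrt\Lambda)$. Hence
$$\|\bar r-r-J\delta\|_*=O(\theta\|r\|_*+\alpha\sqrt{Wm}).$$
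The claim follows for small $\theta$. ∎

**Polishing.** A full step with $\alpha=0$ preserves $\eta$ and every product $f_es_e$. It changes all values and flows by factors $1+O(\|r\|_*)$, so it at least halves $\|r\|_*$, even in the new norm. Repeating it converges to a good state with $r=0$, the same $\eta$, and all values and flows within a factor 2 of the original ones.

**Sampled steps.** Fix $\alpha=c\theta/\sqrt{Wm}$ for a small constant $c$. Fix $K=C\log n$ for a constant $C$ that is large in terms of $\theta$. Suppose that numbers $\sigma_e$ and probabilities $\pi_e$ satisfy
$$f_e^2(\nabla_ex)^2\le\sigma_e\|x\|^2\ \text{ for all }x,\qquad \pi_e\ge\min\{1,\,K(z_e^2/\alpha+\alpha+\sigma_e)\}. \tag{3}$$
A *sampled step* updates $\eta$ and $y$ as in the full step. Independently for each edge, it sets
$$f_e^+=f_e+(\bar f_e-f_e)/\pi_e$$
with probability $\pi_e$, and $f_e^+=f_e$ otherwise.

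**Lemma 5.** W.h.p. all states are good during $\mathrm{poly}(n)$ sampled steps from the initial state.

*Proof.* Stop the process at the first state that is not good. Let $\zeta_e=(f_e^+-\bar f_e)/f_e$. It has conditional mean zero, and it vanishes if $\pi_e=1$. If $\pi_e<1$, then $\sigma_e\le1$. In that case Lemma 4, (3) and $|z_e|\le z_e^2/\alpha+\alpha$ give
$$|\zeta_e|=O(1/K),\qquad \mathbb E\zeta_e^2=O(\alpha/K),\qquad \sigma_e\,\mathbb E\zeta_e^2=O(z_e^2+\alpha^2)/K .$$
In particular all flows and slacks stay positive, and the norm changes by a factor at most 2.

*Residual.* We have $r^+-\bar r=\sum_e\zeta_ef_e\nabla_e$. The summands are independent, have mean zero, and have dual norm at most $|\zeta_e|\sqrt{\sigma_e}=O(1/K)$. Their total variance is $O(1/K)$. By Bernstein's inequality, $\|r^+-\bar r\|_*\le\theta/10$ w.h.p. With Lemma 4, $\|r^+\|_*\le\theta/2$ in the old norm, and hence at most $\theta$ in the new one.

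*Products.* We have
$$f_e^+s_e^+-1=(1-\alpha)(f_es_e-1)+\zeta_ef_es_e^+,\qquad f_es_e^+\le2.$$
Initially $f_es_e=1$. So at any fixed time, $f_es_e-1$ is a sum of martingale differences of size $O(1/K)$. Their total conditional variance is $O(\alpha/K)\sum_{k\ge0}(1-\alpha)^{2k}=O(1/K)$. Freedman's inequality bounds the probability that $|f_es_e-1|>\theta$ by $2e^{-\Omega(\theta^2K)}$.

A union bound over steps and edges finishes the proof. ∎

### 2.3 Stability of the flows

Let $M$ be the least power of two with $M\ge56Wm$.

**Lemma 6.** If two good states have $\eta'/\eta\in[1/2,2]$, then $f_e/M\le f'_e\le Mf_e$ for all $e\in E$.

*Proof.* By polishing and symmetry, it suffices to prove $f'_e\le14Wm\,f_e$ when both residuals vanish.

Put $\lambda_v=y'_v/y_v$, $\lambda_0=1$ and $h_v=\lambda_v+|\ln\lambda_v|$. Both flows are circulations, so
$$\sum_{a\in A\cup E}\big(f'_a\nabla_a\ln\lambda-f_a\nabla_a\lambda\big)=0 .$$
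We bound each term from below.

- An ownership arc $(v,w)$ contributes $f_a(\lambda_v\ln(\lambda_v/\lambda_w)-\lambda_v+\lambda_w)\ge0$.
- A subsidy arc contributes $Wd_v(\lambda_v-1-\ln\lambda_v)\ge Wd_v(h_v/4-1)$.
- A leak arc contributes $f_a\big(\frac{\eta'}{\eta}\lambda_v\ln\lambda_v-\lambda_v+1\big)\ge-\lambda_vf_a\ge-2f'_a$. These terms sum to at least $-4Wm$.

Now consider $e=(v,w)\in E$. We have $\lambda_w/\lambda_v=(1-s_e)/(1-s'_e)\ge1-s_e$, so $f_e\nabla_e\lambda\le f_es_e\lambda_v\le2h_v$.

If $s'_e\le1/2$, then $\nabla_e\ln\lambda\ge1-\lambda_w/\lambda_v\ge s_e-2s'_e$. If $s'_e>1/2$, then $f'_e\le4$. In both cases $e$ contributes at least $f'_es_e-4-6(h_v+h_w)$.

Since $W/4\ge6$, the subsidy terms absorb all terms in $h$. Summing gives $\sum_ef'_es_e\le6Wm+4m\le7Wm$. Finally, $1/s_e\le2f_e$. ∎

## 3. Implementing a step in $\tilde O(n)$ operations

### 3.1 Eulerian systems with arbitrary weights

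Our weights span an exponential range, so we first extend (T1). Treating one scale at a time follows [CKP+, Appendix F].

**Lemma 7.** Take a connected Eulerian digraph with $\mu\le\mathrm{poly}(n)$ arcs and arbitrary positive weights, and $b\perp\mathbf1$. In $\tilde O(\mu)$ operations one can w.h.p. find $\delta$ with $\|\mathcal L\delta-b\|_{\mathcal L,*}\le n^{-c}\|b\|_{\mathcal L,*}$.

*Proof.* Let $T$ be a maximum-weight spanning tree, ignoring directions. Use the coordinates $\xi_t=\sqrt{\omega_t}\,\nabla_tx$ for $t\in T$. Then $\frac12\|\xi\|_2^2\le\|x\|_{\mathcal L}^2\le\mu^2\|\xi\|_2^2$. Write the system in these coordinates as $B\xi=b$. It suffices to make its relative Euclidean residual polynomially small.

Put $D(t,t')=\min(\omega_t/\omega_{t'},\omega_{t'}/\omega_t)^{1/2}$. We claim that
$$|B_{tt'}|\le\mu D(t,t'),\qquad |(B^{-1})_{t't}|\le2D(t,t'). \tag{4}$$

For the first bound, $\sqrt{\omega_t\omega_{t'}}B_{tt'}=\langle\mathcal L\mathbf1_{S'},\mathbf1_S\rangle$, where $S,S'$ are the tail sides of $t,t'$ in $T$. Only arcs crossing $S$ contribute, each at most $\omega_t$.

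For the second, $(B^{-1})_{t't}=\sqrt{\omega_t\omega_{t'}}\,\nabla_{t'}x$, where $\mathcal Lx=\nabla_t$. From $\frac12\omega_t(\nabla_tx)^2\le\|x\|^2_{\mathcal L}=\nabla_tx$ we get $0\le\nabla_tx\le2/\omega_t$. Away from the ends of $t$, each $x_v$ is an average of the values at its in-neighbours. By the maximum principle, $|\nabla_{t'}x|\le2/\omega_t$.

Reversing all arcs transposes $\mathcal L$ and exchanges the roles of $t$ and $t'$. This completes (4). The bounds also hold for each principal submatrix $B_I$, which belongs to the Eulerian graph obtained by contracting $T\setminus I$.

Let $X$ be a large power of $n$. Greedily split the tree arcs into groups with weights in $[w_k,Xw_k)$, where $w_{k+1}\ge Xw_k$. Split $b=\sum_kb_k$ accordingly. Let $I_k$ be the set of tree arcs with weights in $[w_k/X,X^2w_k)$, and put $\xi_k=B_{I_k}^{-1}b_k$.

The vector $B\xi_k-b_k$ vanishes on $I_k$. By (4) and $D(t,t')D(t',t'')\le D(t,t'')$, its other entries are at most $2\mu^2X^{-1/2}\|b_k\|_1$ in absolute value. So $\sum_k\xi_k$ is accurate enough. Since $\|B\|_2\le\mu^2$, it suffices to compute each $\xi_k$ to polynomially small relative error.

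In the graph of $B_{I_k}$, arcs of weight at least $X^2w_k$ are loops. Round the other weights down to multiples of $w_k/X^2$. Restore balance by changing each arc of $I_k$ by at most $\mu w_k/X^2$. This changes the entries of $B_{I_k}$ by $O(\mu^2/X)$, which is harmless because $\|B_{I_k}^{-1}\|_2\le2$.

After scaling, the weights are integers of size $O(X^4)$, so (T1) applies. Each arc survives in $O(1)$ of these graphs. Each graph is built in time nearly linear in its size by compressing $T$ to the ends of its arcs and their lowest common ancestors. ∎

### 3.2 The data structure

An *epoch* is a maximal run of steps in which $\eta$ falls by a factor at most 2. At its start, record the flow $f^0$ and compute a maximum spanning forest $T$ of $(V,E)$ for the weights $f^0$.

An edge has *level* $k$ if currently $2^k\le f_e<2^{k+1}$. The *$k$-classes* are the components of $\{t\in T:f^0_t\ge M^32^k\}$. Each class has a fixed representative, which can be looked up in $O(\log n)$ time in Kruskal's merge tree.

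For an edge $e=(v,w)$ of level $k$, let $\hat e=(\hat v,\hat w)$ join the representatives of the $k$-classes of its ends. By Lemma 6, every tree edge between $v$ and $\hat v$ currently carries at least $M^2f_e/2$. Cauchy–Schwarz along this path, and the same argument for $w$, give
$$f_e|x_v-x_{\hat v}|\le\frac{\|x\|}{2M},\qquad f_e|\nabla_ex-\nabla_{\hat e}x|\le\frac{\|x\|}{M},\qquad \sum_ef_e^2(\nabla_{\hat e}x)^2\le3\|x\|^2. \tag{5}$$

Suppose $\hat e$ is not a loop. Lemma 6 gives $f^0_e\ge2^k/M$, so both of its classes meet a tree edge $t$ with $2^k/M\le f_t^0<M^32^k$. Each tree edge qualifies for $O(\log M)$ levels. Thus only $\tilde O(n)$ pairs (level, class) can occur, and they are known at the start of the epoch.

Within each level, bundle parallel non-loop edges $\hat e$, and group the bundles by size within factors of 2. This gives simple graphs whose disjoint union has $\tilde O(n)$ vertices. Apply (T2) to this union.

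The non-loop edges are now partitioned into *pieces* $Q$, with $\sum_Q|V(Q)|=\tilde O(n)$. The edges of a piece share a level $k$; put $f_Q=2^{k+1}$. Let $d_v^Q$ be the degree of $v$ in $Q$, with multiplicity. Let $x_Q$ be the degree-weighted mean of $x$ on $Q$.

Cheeger's inequality gives $\sum_vd^Q_v(x_v-x_Q)^2\le\kappa\sum_{e\in Q}(\nabla_{\hat e}x)^2$ with $1\le\kappa=\mathrm{polylog}\,n$. With (5),
$$\sum_Qf_Q^2\sum_{v}d_v^Q(x_v-x_Q)^2\le12\kappa\|x\|^2. \tag{6}$$

For each pair $(Q,v)$, keep the incident bundles in a balanced tree that records their sizes and total flows. This gives indexed access to the incident edges, and it gives their net outflow $\varphi_v^Q$. Also maintain the net outflow of $f$ at each vertex of $V$, so that $r$ is available in $O(n)$ operations. Slacks are computed on demand.

Starting an epoch costs $\tilde O(m)$. Changing one $f_e$ costs amortized $\tilde O(1)$.

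### 3.3 Sampling

For $e\in Q$, (5) gives
$$f_e^2(\nabla_ex)^2\le4f_Q^2\big((x_{\hat v}-x_Q)^2+(x_{\hat w}-x_Q)^2\big)+2\|x\|^2/M^2 .$$
If $\hat e$ is a loop, only the last term is present. By (6), we may take
$$\sigma_e=48\kappa/d^Q_{\hat v}+48\kappa/d^Q_{\hat w}+2/M^2,$$
again with only the last term for loops. Taking $x=\delta$ shows that $z_e^2/\alpha+\alpha+\sigma_e\le t_0+t_{Q,\hat v}+t_{Q,\hat w}$, where
$$t_0=\alpha+\frac{4}{\alpha M^2},\qquad t_{Q,v}=\frac{48\kappa}{d_v^Q}+\frac{4f_Q^2(\delta_v-\delta_Q)^2}{\alpha}.$$

Mark each edge of $E$ with probability $\min(1,3Kt_0)$. Independently, for each pair $(Q,v)$, mark each incident edge with probability $\min(1,3Kt_{Q,v})$. The probability $\pi_e$ that $e$ is marked is explicit and satisfies (3).

Geometrically distributed skips list the marked edges in $\tilde O(1)$ time each, plus $\tilde O(n)$ overhead. By (6), their number is w.h.p. $\tilde O(\alpha m+1/\alpha+n)=\tilde O(n)$.

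### 3.4 Computing a Newton direction

Set $W=C\kappa/\theta^2$ for a large constant $C$. We build an Eulerian graph with $\tilde O(n)$ arcs whose Laplacian satisfies
$$|\langle(\mathcal L-J)\delta,x\rangle|\le3\theta\|\delta\|\|x\|. \tag{7}$$
It consists of the auxiliary arcs, with weights $f_a$, and three further sets of arcs.

**(i) Sampled edges.** Sample edges with $\pi_e\ge\min(1,K\sigma_e)$, using §3.3 with $\delta=0$. Add each sampled edge in both directions with weight $f_e^2/\pi_e$. By the matrix Bernstein inequality, w.h.p. these arcs reproduce the form $\sum_Ef_e^2\nabla_e\delta\nabla_ex$ up to $\theta\|\delta\|\|x\|$.

**(ii) Flow within pieces.** In each piece, route the net outflows $\varphi_v^Q$ greedily along at most $|V(Q)|$ new arcs. These go from vertices with $\varphi^Q_v>0$ to vertices with $\varphi^Q_v<0$. Their weights $\omega_a$ at $v$ total $|\varphi_v^Q|\le f_Qd_v^Q$. By Cauchy–Schwarz,
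$$\Big|\sum_a\omega_a\delta_{\mathrm{tail}(a)}\nabla_ax\Big|^2\le\Big(\sum_{Q,v}d_v^Q\delta_v^2\Big)\Big(2\sum_{Q,v}f_Q^2d_v^Q(x_v-x_Q)^2\Big).$$
By (5) and (2), the first factor is at most $2\sum_vd_v\delta_v^2+4m\|\delta\|^2/M^2\le3\|\delta\|^2/W$. By (6), the second is at most $24\kappa\|x\|^2$. So these arcs contribute at most $\theta\|\delta\|\|x\|$.

**(iii) Restoring balance.** The graph built so far has net out-weights $r'$ with
$$\langle r'-r,x\rangle=\sum_ef_e(\nabla_{\hat e}x-\nabla_ex).$$
Hence $\|r'\|_*\le2$ by (5).

View the auxiliary arcs and the sampled edges as an undirected network, with their weights as conductances. Its energy norm is within a factor 2 of $\|\cdot\|$. We find a flow $h$ in it with net outflow exactly $-r'$ and energy $\sum_ah_a^2/\omega_a=O(1)$.

To do so, take the flow induced by the potentials from Lemma 7, and route the remaining demand on a maximum spanning tree. Tree routing has energy at most $\mu^2$ times the squared dual norm of that demand, which is negligible. Add each $h_a$ as an arc of weight $|h_a|$ in the direction of the flow. By Cauchy–Schwarz and (2), these arcs contribute $O(\|\delta\|_\infty\|x\|)\le\theta\|\delta\|\|x\|$.

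The graph is now Eulerian and satisfies (7). By Lemma 3, $\|\cdot\|_{\mathcal L}$ and $\|\cdot\|$ agree up to a constant factor. Apply Lemma 7 with right-hand side $-r$, extended to the ground so that it sums to zero. Shift the solution so that $\delta_0=0$.

We obtain $\|\mathcal L\delta+r\|_*\le\theta\|r\|_*$, and hence $\|\delta\|=O(\|r\|_*)$. By (7), $\|J\delta+r\|_*=O(\theta)\|r\|_*$. So $\delta$ is a Newton direction.

## 4. Proof of Theorem 1

### Part (a)

Take sampled steps until $\eta\le\varepsilon/(24Wm)$. There are $O(\log(n/\varepsilon))$ epochs. Each has $\tilde O(\sqrt m)$ steps and costs $\tilde O(m+n\sqrt m)=\tilde O(n\sqrt m)$.

Then polish until $\|r\|_1\le1$. When $r=0$, the leaks total $2Wm$, so $p_j\le2Wm/\eta$ and $f_e\le4Wm/\eta$. Every good state therefore satisfies these bounds up to a factor 2, which gives $\|r\|_1\le\mathrm{poly}(n)\|r\|_*/\eta$. Thus $O(\log(n/\varepsilon))$ polishing steps suffice, at cost $\tilde O(m)$ each.

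Let $P=\max_jp_j$. Since $u_{ij}\beta_i<p_j$, every $y_v$ is at most $2P$ times its initial value. Hence $Wm\le\Lambda\le2P\eta\cdot2Wm$, which gives
$$P\ge1/(4\eta)\ge6Wm/\varepsilon.$$

The first two sums in (1) total at most $2Wm+\Lambda+1$. The third is at most $\sum_ef_es_e\le2m$. So the left side of (1) is at most $6Wm\le\varepsilon P$. ∎

### Part (b)

If $\log U>n^3$, use Theorem 2. Otherwise put $D=(4nU)^{4n}$ and run part (a) with $\varepsilon$ small enough that $\sqrt P\ge6WmD^7$. Then $\log(1/\varepsilon)=O(n\log(nU))$. Let $F=\{e:f_e^2\ge P\}$.

Consider the cone $\mathcal K$ of nonnegative vectors $(p,\beta,f)$ satisfying
$$\sum_jf_{ij}=p_i,\qquad\sum_if_{ij}=p_j,\qquad u_{ij}\beta_i\le p_j\ \text{ with equality on }F,\qquad f=0\text{ off }F .$$

**Every nonzero point of $\mathcal K$ is an equilibrium with $p,\beta>0$.** Some $p_i$ is positive. Buyer $i$ then spends on an edge of $F$, so $\beta_i>0$. Hence every good that $i$ likes has positive price. Strong connectivity gives the claim.

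**The computed point is close to $\mathcal K$.** All subdeterminants of the constraint matrix are at most $D$. Indeed, after expanding along unit rows, a nonsingular submatrix has at most $2n$ flow columns and $2n$ other columns.

The computed point violates each constraint by at most $2\sqrt P$. On $F$ this follows from $p_j-u_{ij}\beta_i=p_js_e\le2P/f_e$. By the sensitivity theorem [S, Theorem 10.5], its $\ell_\infty$ distance to $\mathcal K$ is at most the number of variables, times $D$, times the largest violation. So some $(p^*,\beta^*,f^*)\in\mathcal K$ lies within distance $6mD\sqrt P\le P/D^5$.

Every extreme ray of $\mathcal K$ has an integer generator with prices in $[1,D]$. Therefore $\min_jp_j^*\ge\max_jp^*_j/D\ge P/(2D)$.

**Price ratios can be recovered.** A *group* is a connected component of the graph on $V$ formed by $F$ and the ownership arcs. The values $(p,\beta)$ of any two nonzero points of $\mathcal K$ are proportional on each group.

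To see this, let $S$ be the part of a group where their ratio is largest. No edge of $F$ crosses $S$. So at both points, the ownership arcs leaving $S$ carry as much money as those entering it. The leaving arcs are scaled by the largest ratio and the entering arcs by smaller ratios. Hence no arc crosses $S$, and $S$ is the whole group.

It follows that for $j,k$ in one group, $p_j^*/p_k^*$ has numerator and denominator at most $D$. It differs from $p_j/p_k$ by at most $8/D^3<1/(2D^2)$. Continued fractions recover it in $O(\log D)$ operations. Every buyer has an edge in $F$, so we obtain $(p^*,\beta^*)$ up to one positive factor per group.

Bellman–Ford in multiplicative form now finds factors such that $u_{ij}\beta_i\le p_j$ on all of $E$. Such factors exist because $(p^*,\beta^*)$ is feasible. Rescaling $f^*$ group by group shows that the resulting prices are equilibrium prices. One maximum flow computation on $F$ finds an allocation.

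These steps cost $\tilde O(mn+n^2\log(nU))$. We verify the output, and restart if it is wrong or the time bound is exceeded. ∎

## 5. The strongly polynomial algorithm

This section is independent of §§2–4, and its notation is local.

### 5.1 The outer loop

Let $F^*$ be the set of edges that are best edges in every equilibrium. For $F\subseteq F^*$, an *$F$-allocation* is a pair $(p,f)$ with $p>0$ such that:

- all edges of $F\cup\operatorname{supp}f$ are best edges;
- $f\ge0$ outside $F$;
- no buyer overspends and no good is oversold.

Its surpluses are $s_j=p_j-\sum_if_{ij}$, and its potential is $\phi(p,f)=\|s\|_\infty/(\prod_jp_j)^{1/n}$. Let $\Psi(F)$ be the minimum of $\phi$ over $F$-allocations supported on $F$. Garg and Végh [GV, §3] prove the following.

**(G1)** An $F$-allocation supported on $F$ with $\phi\le(n-1)^2\Psi(F)$ can be found in strongly polynomial time $O(n^4\log n)$.

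**(G2)** If an $F$-allocation has $\phi<\Psi(F)/(n(m+1))$, then some edge joining two components of $(V,F)$ has $f_e>\|s\|_1$. Every such edge lies in $F^*$.

**(G3)** An $F$-allocation with $\phi=0$ yields an equilibrium in $O(mn)$ time.

We prove the following, which they achieve in $O(n^9\log^2n)$ operations.

**Proposition 8.** Given an $F$-allocation $(\hat p,\hat f)$ supported on $F$ with $\phi>0$, one can find an $F$-allocation with $\phi<\phi(\hat p,\hat f)/(n^3(m+1))$. This takes $O(n^4\log^2n)$ expected operations on rationals of polynomial size.

Theorem 2 follows. Start from $F=\emptyset$ and apply (G1). If $\phi=0$, finish with (G3). Otherwise apply Proposition 8, add the edge given by (G2) to $F$, and repeat. There are at most $2n$ rounds. Only $F$ passes between rounds, so the sizes of the numbers do not accumulate.

### 5.2 A monotone system

Scale the input so that $\|s\|_1=1/2$, and put $\hat\beta_i=\min_j\hat p_j/u_{ij}$. Contract the components of $(V,F)$ to *nodes* $1,\dots,N$, where $N\le2n$. A node without goods is a single buyer, which we call *lone*.

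A variable $y_v$ multiplies all $\hat p_j$ and $\hat\beta_i$ in node $v$. Each edge $(b_i,g_j)$ between distinct nodes becomes an arc with *gain* $\gamma_e=u_{ij}\hat\beta_i/\hat p_j\le1$. Add a ground node $0$ with $y_0=1$, and ground arcs $(0,v)$ of gain 1.

Let $(Ly)_v$ be the total price of the goods in $v$ minus the total budget of the buyers in $v$. The entries of $Ly$ sum to zero, and $\|L\mathbf1\|_1\le2\|s\|_1=1$. Write $x(S)=\sum_{v\in S}x_v$. Only agents whose good and buyer are separated by $S$ contribute to $(Lx)(S)$. Therefore
$$(Lx)(S)\ge0\quad\text{whenever }x\ge0\text{ on }S\text{ and }x\le0\text{ off }S. \tag{8}$$

Let $\lg$ be the piecewise linear interpolation of $\log_2$ at the powers of two, so that $\lg\le\log_2\le\lg+1$. Put $\ell_v=k_v\lg y_v$. Here $k_v$ is the number of goods in $v$, or $1/n$ if $v$ is lone. For $b\in\mathbb R^N$ consider the system
$$\begin{aligned}&(Ly)_v+\ell_v+f(\text{out of }v)-f(\text{into }v)=b_v&&(v\ne0),\\&f_e\ge0,\qquad\gamma_ey_v\le y_w\ \text{ with equality if }f_e>0&&(e=(v,w)).\end{aligned} \tag{9}$$
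An arc with $\gamma_ey_v=y_w$ is *tight*. The ground arcs force $y\ge1$.

**Lemma 9.** Solutions of (9) for $b\le b'$ satisfy $y\le y'$. Every solution satisfies $\sum_vb_v\le\sum_v\ell_v\le\|b\|_1+1$.

*Proof.* Let $S=\{v:y_v>y'_v\}$. No arc entering $S$ is tight for $y$, and no arc leaving $S$ is tight for $y'$. If $S\neq\emptyset$, summing the equations over $S$ and applying (8) to $y-y'$ gives $b(S)>b'(S)$. This is a contradiction.

Summing all equations shows that $\sum_v\ell_v-\sum_vb_v$ is the flow out of the ground, which is nonnegative. For the upper bound take $S=\{v:y_v>1\}$. No tight arc enters $S$, and $(Ly)(S)\ge(L\mathbf1)(S)\ge-1$ by (8). Hence $\sum_v\ell_v=\ell(S)\le b(S)+1$. ∎

Let $\nu_v\ge1$ be the number of buyers and goods in $v$, so $\sum_v\nu_v=2n$. Let $H=C\lceil\log_2n\rceil$ for a large constant $C$. Draw $b^\circ\in\mathbb R^N$ with density
$$\psi(b^\circ)=\prod_v\tfrac14\,2^{-\lfloor|b^\circ_v|\rfloor}.$$
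We follow the solution of (9) along the segment
$$b(\tau)=b^\circ+\tau\nu,\qquad-H\le\tau\le H.$$
With probability at least $0.9$ we have $\|b^\circ\|_\infty\le H/2$.

**Lemma 10.** If $\|b^\circ\|_\infty\le H/2$, a solution for $b(H)$ yields the allocation required by Proposition 8.

*Proof.* Let $p$ be the prices scaled by $y$. All edges of $F$, and all edges corresponding to tight arcs, are best edges for $p$. By Lemma 9, $nH\le\sum_v\ell_v\le3nH+1$.

Each lone buyer has an arc of gain 1 to a node with goods. So the lone buyers together contribute at most $\max_j\log_2(p_j/\hat p_j)$ to $\sum_v\ell_v$. Hence $\sum_j\log_2(p_j/\hat p_j)\ge nH/2$, and the geometric mean of the prices has grown by a factor at least $2^{H/2}$.

Discard the ground flow. By (9), the money imbalances of the nodes total $O(nH)$ in absolute value. Choose flows on $F$, of either sign, that balance all but one vertex in each node. Then, at each overspending buyer or oversold good, lower positive flows until the excess is gone.

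The total reduction is $O(nH)$, so we obtain an $F$-allocation with $\|s\|_1=O(nH)$. Initially $\|s\|_\infty\ge1/(2n)$. Thus $\phi$ has been multiplied by $O(n^2H\,2^{-H/2})$, which is below $1/(n^3(m+1))$ for large $C$. ∎

### 5.3 Bases and cells

A *basis* consists of a forest $T$ of arcs on $\{0,\dots,N\}$, ignoring directions, and integers $j_v\ge0$. Its *basic solution* is defined by the equations of (9) and the following rules:

- all arcs of $T$ are tight;
- $f=0$ off $T$;
- $\ell_v$ is replaced by its affine piece on $[2^{j_v},2^{j_v+1}]$.

Tightness fixes $y$ on the tree containing the ground. On every other tree it fixes $y$ up to one *scalar*.

This linear system is nonsingular. In a homogeneous solution, sum the equations over the trees with positive scalar. By (8) and the positive slopes of $\ell$, there are no such trees. Likewise there are none with negative scalar, and then $f=0$ because $T$ is a forest. Thus the scalars and the flows on $T$ are affine coordinates for $b$.

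To break ties, give the arcs distinct powers of two as costs, with the ground arcs cheapest. A basis is *admissible* if every tight non-tree arc inside a tree closes a cycle of positive signed cost, traversed in the direction of that arc. Equivalently, such arcs have positive reduced cost, for potentials that give the tree arcs reduced cost zero. No cycle has signed cost zero.

For an admissible basis, consider the set of $b$ whose basic solution satisfies (9) and $2^{j_v}\le y_v<2^{j_v+1}$. If this set has nonempty interior, call it a *cell*. In the coordinates above, a cell is the product of a polyhedral set of scalars and the orthant of nonnegative flows on $T$.

Distinct cells have disjoint interiors. Indeed, $b$ determines $y$ by Lemma 9. At an interior point, $T=\operatorname{supp}f$ and no tight arc joins two trees. So $f$ is the unique cheapest flow on the tight arcs with the required net outflows, and $T$ is determined too.

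### 5.4 How much the flows can decrease

Primes now denote derivatives in $\tau$ within a cell. Put $R=\|b^\circ\|_\infty$. Deleting $e\in T$ splits its tree into a *tail side* and a *head side*.

**Lemma 11.** If the head side of $e$ contains the ground, then $f'_e>0$. For almost every $b^\circ$,
$$\int\sum_{e\in T}\max(0,-f'_e)\,d\tau=O(n^2(H+R)^2),$$
where the integral is over those $\tau\in[-H,H]$ for which $b(\tau)$ lies in a cell.

*Proof.* By Lemma 9, the rates $\rho_v=y'_v/y_v$ are nonnegative. They are constant on each tree and zero on the ground tree.

Suppose the head side of $e$ contains the ground, and let $S$ be the tail side. Then $f_e=b(S)-\ell(S)-(Ly)(S)$. Since $y'=0$ on $S$, (8) gives $(Ly')(S)\le0$. Hence $f'_e\ge\nu(S)>0$.

Otherwise let $\rho$ be the rate of the tree of $e$. Let $S$ consist of the head side and all trees of rate greater than $\rho$. The only arc of $T$ crossing $S$ is $e$, so
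$$f_e=(Ly)(S)+\ell(S)-b(S).$$
Apply (8) to $y'-\rho y$, and put $X=4n(H+R)+1\ge2\|b\|_1+1$. With Lemma 9 we get
$$f'_e\ge\rho\,(Ly)(S)-2n=\rho\,\big(f_e-\ell(S)+b(S)\big)-2n\ge-\rho X-2n. \tag{10}$$

Consider a tree that does not contain the ground and has $q$ nodes with goods. If a lone buyer $v$ is a leaf, its equation gives $f'_e\ge-\ell'_v$ for its arc. Remove these leaves. The remaining lone buyers are pairwise nonadjacent and have degree at least 2, so at most $2q$ arcs remain. Using (10) for them and for the ground tree,
$$\sum_{e\in T}\max(0,-f'_e)\le2nN+\sum_v\ell'_v+2X\sum_{v\text{ with goods}}\rho_v .$$

Along the segment $y$ is nondecreasing and at least 1. Also $\sum_v\ell_v\le X$, and $\sum_{v\text{ with goods}}\ln y_v\le X+n$. Integration gives the bound $4nNH+X+2X(X+n)$. ∎

**Lemma 12.** The expected number of times the segment leaves a cell through a facet $f_e=0$ is $O(n^2H^2)$.

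*Proof.* Fix a cell and an arc $e$ with $f'_e=-\chi<0$ in it. Use the coordinates $x=f_e$ and $\xi$, where $\xi$ collects the other flows and the scalars. The cell is $[0,\infty)\times\Xi$. Let $\Gamma$ be the absolute Jacobian determinant of the affine map $(x,\xi)\mapsto b[x,\xi]$, and put
$$I(\tau)=\Gamma\int_\Xi\psi(b[0,\xi]-\tau\nu)\,d\xi .$$

The segment meets the facet exactly when $b^\circ=b[0,\xi]-\tau\nu$ for some $(\tau,\xi)$. This parametrization has Jacobian $\chi\Gamma$. So the probability of meeting the facet is $\chi\int_{-H}^HI(\tau)\,d\tau$.

Raising $x$ by at most 1 changes at most two coordinates of $b$, each by at most 1. It therefore changes $\psi$ by a factor at most 4. Integrating over $0\le x\le1$ shows that $b(\tau)$ lies in the cell with probability at least $I(\tau)/4$.

Thus the probability of meeting the facet is at most $4\chi$ times the expected time spent in the cell. Sum over cells and arcs, and apply Lemma 11 with $\mathbb ER^2=O(\log^2n)$. ∎

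### 5.5 Proof of Proposition 8

Suppose $R\le H/2$. By Lemma 9, $\sum_vj_v=O(n^2H)$ along the segment. So only $2^{O(n\log n)}$ cells are relevant.

Call $b^\circ$ *generic* if no endpoint of the segment lies on a facet hyperplane of these cells, and no point of the segment lies on two distinct ones. The nongeneric vectors lie on $2^{O(n\log n)}$ exceptional hyperplanes. Assume for now that $b^\circ$ is generic.

**Start.** At $\tau=-H$, let $T$ consist of all ground arcs and let all $j_v=0$. Then $y=\mathbf1$, and the flows $(L\mathbf1)_v-b_v$ are positive. The basis is admissible because the ground arcs are cheapest.

**Pivots.** Increase $\tau$ until the segment reaches a facet of the current cell. There are two cases.

1. *The facet constrains the scalars.* Since $y$ is nondecreasing, some arcs become tight, or some $y_v$ reach $2^{j_v+1}$, or both. By genericity, the newly tight arcs all lead from one tree to one other tree. If there are any, add the one of least reduced cost. Increment the affected $j_v$.

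2. *A flow $f_e$ reaches zero.* Delete $e$. If some tight arc leads from the head side to the tail side, add such an arc of least reduced cost.

Choosing the least reduced cost preserves admissibility, as in the dual network simplex method.

The new basis defines a cell whose closure contains the crossing point. If an arc was added, all nonconstant constraints on the remaining scalars are already strict. If only some $j_v$ changed, they become strict when that tree's scalar is raised slightly. If $e$ was only deleted, raise the scalar of the head side slightly. This is possible because, by Lemma 11, that side does not contain the ground.

Near the crossing point, both cells are half-spaces bounded by the same hyperplane, and their interiors are disjoint. So the segment continues into the new cell.

**Number of pivots.** Lemma 12 bounds the expected number of pivots of the second kind by $O(n^2H^2)$. The initial forest is spanning, so arcs are added no more often than they are deleted. There are $O(n^2H)$ increments of the $j_v$.

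**Cost of a pivot.** Each arc change or increment alters $O(1)$ rows and columns of a nonsingular matrix of order at most $2N$. We maintain its inverse by constant-rank updates in $O(n^2)$ operations. Finding the next facet and the entering arc costs $O(m)$. All numbers are ratios of determinants of polynomial size. The expected total is $O(n^4H^2)$.

**Finite randomness.** Sample the sign and the integer part of each $b^\circ_v$, and only $C'n\log n$ fractional bits. The exact vector $b^\circ$ lies within distance $d$ of a given hyperplane with probability $O(\sqrt n\,d)$. For large $C'$, truncation therefore meets no exceptional hyperplane with probability at least $0.9$. In that case the sequence of cells is unchanged.

Restart if $R>H/2$, if the number of basis changes exceeds a large multiple of $n^2H^2$, or if the run does not end with a solution of (9) for $b(H)$. By Markov's inequality, each run succeeds with probability at least $1/2$. Lemma 10 completes the proof of Proposition 8, and hence of Theorem 2. ∎

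## References

- [BBG+] A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. arXiv:2004.08432.
- [BLN+] J. van den Brand, Y. T. Lee, D. Nanongkai, R. Peng, T. Saranurak, A. Sidford, Z. Song, D. Wang. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS 2020.
- [CKK+] M. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. Rao, A. Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018; arXiv:1811.10722.
- [CKP+] M. Cohen, J. Kelner, J. Peebles, R. Peng, A. Rao, A. Sidford, A. Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. STOC 2017; arXiv:1611.00755.
- [CLS] M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
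- [DGM] R. Duan, J. Garg, K. Mehlhorn. An improved combinatorial polynomial algorithm for the linear Arrow–Debreu market. SODA 2016; arXiv:1510.02694.
- [DH] D. Dadush, N. Hähnle. On the shadow simplex method for curved polyhedra. Discrete Comput. Geom., 2016.
- [DM] R. Duan, K. Mehlhorn. A combinatorial polynomial algorithm for the linear Arrow–Debreu market. arXiv:1212.0979.
- [E] B. C. Eaves. A finite algorithm for the linear exchange model. J. Math. Econom., 1976.
- [GV] J. Garg, L. Végh. A strongly polynomial algorithm for linear exchange markets. Oper. Res. 71 (2023), 487–505; arXiv:1809.06266.
- [J] K. Jain. A polynomial time algorithm for computing an Arrow–Debreu market equilibrium for linear utilities. SIAM J. Comput. 37 (2007), 303–318.
- [JLSW] H. Jiang, Y. T. Lee, Z. Song, S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. STOC 2020; arXiv:2004.04250.
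- [S] A. Schrijver. *Theory of Linear and Integer Programming.* Wiley, 1986.
- [Y] Y. Ye. A path to the Arrow–Debreu competitive market equilibrium. Math. Program., 2008.
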